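\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\Ult}{\operatorname{Ult}}
\newcommand{\K}{\bar K}
\newcommand{\mo}{\vartriangleleft}

\begin{document}

\title[Gaps Larger than Two]{On the Strength of Gaps Larger than Two at
$\aleph_\omega$ and at a Measurable Cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $3\le n<\omega$. We show that ``$\aleph_\omega$ is a strong limit and
$2^{\aleph_\omega}=\aleph_{\omega+n}$'' is equiconsistent with a
$(\kappa+n)$-strong cardinal $\kappa$. Thus $o(\kappa)=\kappa^{+n}$, which
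gives gap $n$ at some singular cardinal, does not give it at $\aleph_\omega$.
Gitik and Mitchell had obtained this lower bound under the additional
assumption of GCH below the singular cardinal. We also find the strength of the
hypothesis of Woodin's construction for larger gaps: if $j:V\to M$,
$\crit(j)=\kappa$, ${}^\kappa M\subseteq M$ and
$\kappa^{+\gamma}=\kappa_M^{+\gamma}$ for a successor ordinal $\gamma$ with
$3\le\gamma<\kappa$, then some inner model has an $(\alpha+\gamma)$-strong
cardinal $\alpha$. Both results fail for gap two.
\end{abstract}

\maketitle

\section{Introduction}

M. Gitik and W. Mitchell \cite{GM} proved the following, among other things:

\begin{thm}\label{thm:GM}
Let $2\le n<\omega$ and let $\kappa$ be a strong limit cardinal of cofinality
$\omega$ with $2^\kappa\ge\kappa^{+n}$. Then some inner model has a cardinal
$\alpha$ with $o(\alpha)\ge\alpha^{+n}$. If $n\ge3$ and GCH holds below
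$\kappa$, then some inner model has an $(\alpha+n)$-strong cardinal $\alpha$.
\end{thm}

\begin{rem}
The first bound is optimal if we may choose $\kappa$ \cite{GMa2}, and for $n=2$
it is optimal at $\aleph_\omega$ too \cite{G1}. The second bound is strictly
higher: in an extender model, $o(\alpha)\ge\alpha^{+n}$ holds in the target of
an $(\alpha+n)$-strong embedding, so it reflects below $\alpha$.
\end{rem}

The optimal results for gap two rest on a construction of Woodin (see
\cite{C}). It starts from GCH and an embedding $j:V\to M$ with
$\crit(j)=\kappa$, ${}^\kappa M\subseteq M$ and $\kappa^{++}=\kappa^{++}_M$,
which can be forced from $o(\kappa)=\kappa^{++}$ \cite{G1}. Friedman and Honzik
\cite{FH2} showed that it then costs nothing more to prescribe the continuum
function on the regular cardinals. Ben Shalom \cite{BS} simplified the
construction and carried it out under the assumption
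$\kappa^{+\gamma}=\kappa_M^{+\gamma}$ for successor $\gamma<\kappa$, and Gitik
and Keshet \cite{GK} treated larger $\gamma$. One would like to know whether the
whole picture persists for larger gaps. Can this assumption be had from
$o(\kappa)=\kappa^{+\gamma}$? Can gap $n$ be brought down to $\aleph_\omega$
from $o(\kappa)=\kappa^{+n}$, if GCH is allowed to fail below $\aleph_\omega$,
as it does in models of Woodin's kind?

We show that both answers are negative. In Section \ref{sec:meas} we prove:

\begin{thm}\label{thm:meas}
Let $j:V\to M$ be a definable elementary embedding with $\crit(j)=\kappa$ and
${}^\kappa M\subseteq M$. Let $\gamma$ be a successor ordinal with
$3\le\gamma<\kappa$ and $j(\kappa)\ge\kappa^{+\gamma}$. Then either
$\kappa^{+\gamma}$ is weakly inaccessible in $M$, or some inner model of GCH has
an $(\alpha+\gamma)$-strong cardinal $\alpha>\gamma$.
\end{thm}

So in the absence of such an inner model, if $\kappa$ is measurable and
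$2^\kappa\ge\kappa^{+\gamma}$, then every normal measure concentrates on those
$\alpha$ for which $(\alpha,2^\alpha]$ contains a weakly inaccessible cardinal.
In Sections \ref{sec:recover} and \ref{sec:sing} we prove our main result:

\begin{thm}\label{thm:main}
Let $3\le n<\omega$ and let $\kappa$ be a strong limit cardinal of cofinality
$\omega$ with $2^\kappa\ge\kappa^{+n}$. Assume that $\nu^\omega=\nu$ for all
sufficiently large regular $\nu<\kappa$. Then either $\kappa$ is a limit of
weakly inaccessible cardinals, or some inner model of GCH has an
$(\alpha+n)$-strong cardinal $\alpha$.
\end{thm}

The assumption on $\nu^\omega$ is automatic if $\kappa=\aleph_\omega$, or if
$\kappa$ is the least counterexample to the singular cardinal hypothesis.

\begin{cor}
For $3\le n<\omega$ the following are equiconsistent:
\begin{enumerate}
\item $\aleph_\omega$ is a strong limit and
$2^{\aleph_\omega}=\aleph_{\omega+n}$.
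\item There is $j:V\to M$ with $\crit(j)=\kappa$, ${}^\kappa M\subseteq M$ and
$\kappa^{+n}=\kappa^{+n}_M$.
\item There is a measurable cardinal, and $2^\alpha=\alpha^{+n}$ for all regular
$\alpha$.
\item GCH holds and some $\kappa$ is $(\kappa+n)$-strong.
\end{enumerate}
\end{cor}

\begin{proof}
From (4) we get (2) by taking the derived $(\kappa,\kappa^{+n})$-extender, we
can force (1) by \cite{GMa1}, and we can force (3) by \cite{FH1}. Under (3), any
normal ultrapower witnesses (2). Theorems \ref{thm:meas} and \ref{thm:main} give
an inner model of (4) from (2) and from (1).
\end{proof}

The obstruction in both theorems is weak covering. Between a cardinal $\rho$ and
$\rho^+$, all successor cardinals of the core model have the same cofinality,
while the extenders needed for gap three produce successor cardinals of two
different cofinalities.

The framework for the singular case comes from \cite{Mi,G2,G3,GM}. In
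particular, the reconstruction of extenders from indiscernibles, and the study
of a limit of indiscernibles through the cofinality of the limit of their
orders, are ideas from those papers. We prove the versions that we need. Models
with different cofinalities on different pcf generators appear in \cite{LS}.

\section{Preliminaries}

\subsection{The Core Model}

If some inner model has a strong cardinal, then so does a model $L[\vec E]$, and
iteration moves that cardinal as high as we like. Both theorems then hold. So we
assume that there is no such model, and we let $K$ be the core model, as in
\cite[Section 1]{GM}. It satisfies GCH.

By an \emph{extender of a mouse on $c$} we mean a total extender with critical
point $c$ on its sequence. As in \cite{GM}, the sequence is expanded by the
extenders on $c$ which appear in the ultrapowers by such extenders. The
extenders on $c$ are then well ordered by the Mitchell order $\mo$, and
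comparisons are linear, with increasing critical points. From now on $o(c)$ is
the length of this well order in the core model.

An iteration map $j$ of a mouse $N$ acts on $\Ult(N,E)$ by
$[a,f]\mapsto[j(a),j(f)]$. The part of $\Ult(N,E)$ below its $\omega$-th
cardinal above $\crit(E)$ is contained in $N$, unless $N$ ends too soon after
$E$. In that case too we count its elements as elements of $N$. Only bounded
formulas will be applied to them.

\begin{fact}\label{fact:K}
\begin{enumerate}
\item (Weak covering, \cite{MS}.) If $\eta\ge\omega_2$ is a successor cardinal
of $K$, then $\cf(\eta)\ge|\eta|$.
\item (\cite[Theorem 1.1]{GM}.) Every elementary embedding of $K$ into a
transitive class is the map of an iteration of $K$ without drops.
\item (\cite{S1}.) If $\mu$ is regular in an inner model $M$ and $\mu^+_M$ is a
cardinal, then $\cf(\mu)=\cf(|\mu|)$.
\end{enumerate}
\end{fact}

\subsection{True Cofinalities}

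Let $\kappa$ be a strong limit of cofinality $\omega$, and let $D$ be a
countable set of regular cardinals which is cofinal in $\kappa$. ``Almost all
$d\in D$'' means all sufficiently large $d\in D$, and products are ordered
accordingly.

\begin{defn}
Let $F(d)\le d$ be a limit ordinal for $d\in D$. We say that $F$ has
\emph{class $m$}, where $1\le m<\omega$, if $\prod_{d\in D}F(d)$ has a scale of
length $\kappa^{+m}$. We say that $D$ has class $m$ if the identity on $D$ does.
\end{defn}

Class $m$ passes to restrictions to unbounded sets. If $F$ has class $m$, then
$\cf(F(d))$ tends to $\kappa$, and the set of these cofinalities has class $m$.
We use the following results of Shelah \cite{S2}; see also \cite{AM}.

\begin{fact}\label{fact:pcf}
\begin{enumerate}
\item If $2^\kappa\ge\kappa^{+n}$, then there is a set of class $n$.
\item If $D$ has a subset of class $n$, then it has one which contains almost
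all elements of any other.
\item If $\langle f_\zeta\rangle$ is a scale for a function of class $m\ge2$ and
$\cf(\xi)=\kappa^{+(m-1)}$, then $\langle f_\zeta\mid\zeta<\xi\rangle$ has an
exact upper bound, and this bound has class $m-1$.
\end{enumerate}
\end{fact}

Here (1) is \cite[IX, 5.9]{S2} together with the no holes theorem. For (2), take
the generator for $\kappa^{+n}$ and remove the generators for
$\kappa^{+},\dots,\kappa^{+(n-1)}$.

\subsection{Covering Sets}\label{sub:cov}

Here and in Sections \ref{sec:recover} and \ref{sec:sing}, we fix $n\ge3$ and
assume
\[
(*)\qquad\text{no $\alpha$ is $(\alpha+n)$-strong in $K$.}
\]
So in $K$ every extender on $c$ has size less than $c^{+n}$, and
$o(c)\le c^{+n}$.

\begin{defn}
Let $\eta>\omega_2$ be a limit cardinal of $K$. A \emph{covering set} for $\eta$
is a set $X\prec H_\theta$, with $\theta$ large, such that $\eta\in X$,
${}^\omega X\subseteq X$, $X\cap\eta$ is cofinal in $\eta$, and $|X|<|\eta|$.
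\end{defn}

Let $H$ be the transitive collapse of $X$ and let $\K$ be its core model. We use
the same letter for an element of $X$ and for its collapse. While $X$ is fixed,
cardinals and $\cf$ are computed in $H$ and $o(c)$ is computed in $\K$. We write
$\cf^*$ for cofinality in $V$. Every countable subset of $H$ is in $H$, so
$\cf(\alpha)=\omega$ iff $\cf^*(\alpha)=\omega$. Put
\[
c^{(m)}=(c^{+m})^{\K},\qquad B(c)=\K|c^{(\omega)},\qquad
g[l]=g``[l]^{<\omega}.
\]
We call $B(c)$ the \emph{block} of $c$. The proof of the covering lemma gives
the following.

\begin{fact}\label{fact:cov}
There is an iteration $\langle M_i,E_i\rangle$ of $K$, with increasing critical
points $c_i$, whose last model has $B(\eta)$ as an initial segment. Let $\Theta$
be the first stage with $c_\Theta\ge\eta$, or the last stage if there is none.
The iteration drops before $\Theta$, finitely many times. Consider only stages
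after the last of these drops. Let $j_{ik}:M_i\to M_k$ be the iteration maps,
and let $h_i$ be the Skolem function of $M_i$.
\begin{enumerate}
\item For $i<\Theta$, $M_i$ and $\K$ have the same subsets of $c_i$, and $E_i$
is the $\mo$-least extender of $M_i$ on $c_i$ which is not an extender of $\K$.
So $E_i$ has rank $o(c_i)$. The block of $c_i$ is the same in $\Ult(M_i,E_i)$
and in $\K$, and it is contained in $M_i$. Also $B(\eta)\subseteq M_\Theta$.
\item Let $c=c_i$ with $i<\Theta$, or let $c=\eta$ and $i=\Theta$. Suppose that
$M_i$ and $\K$ have the same subsets of $c$, and that $E$ is the $\mo$-least
extender of $M_i$ on $c$ which is not an extender of $\K$. Then $E\notin H$, and
the generators of $E$ are below $(c^{+n})^{\Ult(M_i,E)}$.
\item $M_i=h_i[l]$ whenever $l$ is above the projectum of $M_i$ and the
generators used before $i$. In particular $\ran(j_{ik})=h_k[c_i]$ for
$i<k\le\Theta$.
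\item The inverse of the collapse, restricted to $\K|\eta$, extends to an
embedding of $M_\Theta$ into a structure in $K$. It carries $h_\Theta$ to a
function $h\in K$.
\end{enumerate}
\end{fact}

For all this see \cite[Section 1.2]{GM}. The alternative treated there, in which
no drop occurs, requires an extender of $K$ with critical point below $\eta$ and
length at least $\eta$, which $(*)$ excludes. In (2), $E\notin H$ is the
maximality of the core model \cite[Theorem 1.1]{GM} applied in $H$; compare the
proof of \cite[Lemma 2.6]{Mi}. The bound on generators comes from the initial
segment condition: otherwise $c$ would be $(c+n)$-strong in $\Ult(M_i,E)$, and
this would reflect to $\K|c$.

\begin{lem}\label{lem:tri}
Let $d\le\eta$ be a cardinal of $\K$ above the last drop. Let $\delta$ be the
least stage with $c_\delta\ge d$, or $\Theta$ if there is none. Then one of the
following holds:
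\begin{enumerate}
\item[(A)] $h_\Theta[l]\cap d$ is cofinal in $d$ for some $l<d$.
\item[(B)] $\delta=i+1$ and $d=c_i^{(m)}$ for some $m$ with $1\le m\le n$.
\item[(C)] $T_d=\{c_i\mid i<\delta,\ j_{i\delta}(c_i)=d\}$ is closed and
unbounded in $d$.
\end{enumerate}
If $\eta$ is inaccessible in $K$, then (C) holds for $\eta$.
\end{lem}

\begin{proof}
Note that $j_{\delta\Theta}$ is the identity below $d$. So if the generators
used before $\delta$ are bounded in $d$, we have (A). If they are unbounded and
$\delta$ is a successor, we have (B). Otherwise the $c_i$ are cofinal in $d$. If
$d\notin M_\delta$, or if $d$ is singularized by a function of the kind used in
the ultrapowers, we have (A) again. In the remaining case
$d=j_{i\delta}(d_i)$ with $d_i\ge c_i$ for all large $i$, and $j_{i\delta}$ is
continuous at $d_i$ unless $d_k=c_k$ for some $k\ge i$. So either (A) holds or
$T_d$ is unbounded. If $i<\delta$ is a limit of stages $k$ with $d_k=c_k$, then
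$d_i=\sup_{k<i}c_k\le c_i$. So $T_d$ is closed.

For the last assertion, (A) for $\eta$ would make $\eta$ singular in $K$, by
Fact \ref{fact:cov}(4).
\end{proof}

\section{Gap $\gamma$ at a Measurable Cardinal}\label{sec:meas}

We prove Theorem \ref{thm:meas}. Let $\lambda=\kappa^{+\gamma}$, and assume that
no $\alpha>\gamma$ is $(\alpha+\gamma)$-strong in $K$. By Fact \ref{fact:K}(2),
$j\restriction K$ is the map of an iteration $\langle M_i,E_i\rangle$ from $K$
to $K^M$, with increasing critical points $c_i$. Let $\kappa_i=j_{0i}(\kappa)$,
and let $\delta$ be least with $\kappa_\delta\ge\lambda$. For $i<\delta$ we have
$c_i\le\kappa_i$, since $\kappa_i$ is moved later. So for $i\le\delta$ every
element of $M_i$ has the form $j_{0i}(f)(a)$, where $f\in K$ has domain
$[\kappa]^{<\omega}$ and $a$ is a finite set of generators used before $i$.

\begin{lem}
The critical points $c_i$, $i<\delta$, are cofinal in $\lambda$.
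\end{lem}

\begin{proof}
First we show that $E_i$ has length less than $\lambda$ for $i<\delta$.
Otherwise $c_i$ is strong up to $\lambda$ in $M_i$, and so
$\lambda=(c_i^{+m})^{M_i}$ for some $m<\gamma$. Since $\kappa_i$ is inaccessible
in $M_i$ and $c_i\le\kappa_i<\lambda$, we get $c_i=\kappa_i$. Thus
$\lambda=j_{0i}((\kappa^{+m})^K)$, and $m$ is a successor because $\lambda$ is
regular. But then $j_{0i}$ is continuous at $(\kappa^{+m})^K$, so
$\cf(\lambda)\le\kappa^{+m}<\lambda$, which is absurd.

Now if $\delta<\lambda$, then fewer than $\lambda$ generators are used before
$\delta$, and so $|\kappa_\delta|<\lambda$. Hence $\delta\ge\lambda$, and the
lemma follows.
\end{proof}

Let $\eta_i=(c_i^+)^{M_i}$ for $i<\delta$. This is a successor cardinal of
$K^M$, and it is below $\lambda$. Each ordinal below $\eta_i$ lies in
$j_{0i}(f)``[c_i]^{<\omega}$ for one of the $\kappa^+$ many functions
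$f:[\kappa]^{<\omega}\to(\kappa^+)^K$ of $K$. Each of these sets meets $\eta_i$
in a bounded set. So $\cf(\eta_i)\le\kappa^+$.

Suppose that $\lambda=\mu^+_M$, and take $i<\delta$ with $c_i>\mu$. Weak
covering in $M$ gives $\cf^M(\eta_i)=\mu$. So $\mu$ is regular in $M$ and
$\cf(\mu)\le\kappa^+$. Since ${}^\kappa M\subseteq M$, in fact
$\cf(\mu)=\kappa^+$. By Fact \ref{fact:K}(3), $|\mu|=\kappa^{+(\gamma-1)}$ has
cofinality $\kappa^+$. But this cardinal is either regular and at least
$\kappa^{++}$, or of cofinality less than $\kappa$. This contradiction shows
that $\lambda$ is weakly inaccessible in $M$.\qed

\section{Recovering the Iteration}\label{sec:recover}

We return to the setting of Section \ref{sub:cov}. The iteration does not belong
to $H$. We show that $H$ can compute its maps on the blocks, up to bounded
error.

\subsection{Limits of Countable Cofinality}

Let $\delta\le\Theta$ be a stage of cofinality $\omega$ and let
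$c=\sup_{i<\delta}c_i$. Assume that $c=c_\delta$ if $\delta<\Theta$, and that
$c=\eta$ if $\delta=\Theta$.

Then $M_\delta$ and $\K$ have the same subsets of $c$. This needs proof only for
$\delta=\Theta$. A subset of $c$ in $M_\Theta$ is definable over a proper
initial segment of $M_\Theta$ which projects to $c$. That mouse is coded by a
subset of $c$ whose initial segments are in $\K$. So it is in $H$, and therefore
in $\K$ by maximality.

Let $\langle i(t)\mid t\in I\rangle$ be a countable family of stages cofinal in
$\delta$. Write $c_t$, $E_t$, $j_t$ for $c_{i(t)}$, $E_{i(t)}$,
$j_{i(t)\delta}$. ``Almost all $t$'' and ``unbounded'' refer to the size of
$c_t$. Every element of $M_\delta$ is in $\ran(j_t)$ for almost all $t$. In
particular this holds for $c$, so $j_t(c_t)\le c$ for almost all $t$.

\begin{defn}
A sequence $\langle y_t\rangle$ of elements of some $\K|c^{(m)}$, $m<\omega$, is
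\emph{captured} if there is $g\in B(c)$ such that $y_t\in g[c_t]$ for almost all
$t$.
\end{defn}

\begin{lem}\label{lem:range}
\begin{enumerate}
\item If $l_t\le c$ and $y_t\in c\cap h_\delta[l_t]$ for all $t$, then there is
$g:[c]^{<\omega}\to c$ in $\K$ with $y_t\in g[l_t]$ for all $t$.
\item A sequence $\langle y_t\rangle$ in $\K|c^{(m)}$ is captured iff
$y_t\in\ran(j_t)$ for almost all $t$.
\end{enumerate}
\end{lem}

\begin{proof}
By weak covering in $H$, all large successor cardinals of $\K$ have uncountable
$\cf^*$.

(1) The function $h_\delta$ is the increasing union of its usual approximations
(see \cite[Lemma 2.3]{Mi}). Their restrictions to $[c]^{<\omega}\times c$ lie in
$M_\delta$, and so in $\K$. The length of this union has the same cofinality for
all the models $M_i$. This cofinality is uncountable, since
$c_i^{(1)}\subseteq h_i[c_i]$ and each approximation reaches only a bounded part
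of $c_i^{(1)}$. So a single approximation serves for all $t$.

(2) If $g\in B(c)$, then for almost all $t$ we have $g\in\ran(j_t)$, and so
$g[c_t]\subseteq\ran(j_t)$. Conversely, let $y_t\in\ran(j_t)$. Since
$c^{(1)},\dots,c^{(m)}$ have uncountable $\cf^*$, some function $p\in B(c)$ with
domain $c$ has every $y_t$ in its range. For almost all $t$, the least
$p$-preimage of $y_t$ is in $\ran(j_t)=h_\delta[c_t]$. Apply (1) and compose
with $p$.
\end{proof}

\begin{defn}
Let $x,y$ be sequences of elements of $\K$, indexed by the same unbounded
$J\subseteq I$. Put $x\sim_0y$ if $x_t=y_t\in V_{c_t}$ for almost all $t$. Put
$x\sim_{m+1}y$ if $x_t\subseteq V_{c_t+m}$ and $y_t\subseteq V_{c+m}$ for almost
all $t$, $y$ is captured, and for every unbounded $J'\subseteq J$:
\begin{enumerate}
\item For every $u\in\prod_{J'}x_t$ there is $v\sim_m$-related to it, that is
$u\sim_mv$, with $v_t\in y_t$ for almost all $t\in J'$.
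\item For every captured $v\in\prod_{J'}y_t$ there is $u$ with $u\sim_mv$ and
$u_t\in x_t$ for almost all $t\in J'$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:sim}
$x\sim_my$ iff $x_t\in V_{c_t+m}$ and $j_t(x_t)=y_t$ for almost all $t$.
\end{lem}

\begin{proof}
We use induction on $m$. The implication from right to left follows from Lemma
\ref{lem:range}(2). Suppose that $x\sim_{m+1}y$. Then $y_t=j_t(x'_t)$ for almost
all $t$. If on an unbounded set we can choose $u_t\in x_t\setminus x'_t$, then
clause (1) gives $j_t(u_t)\in y_t$, which is false. If on an unbounded set we
can choose $u_t\in x'_t\setminus x_t$, then $\langle j_t(u_t)\rangle$ violates
clause (2).
\end{proof}

An element of a block $B(a)$ is coded in $\K$ by a well founded relation of rank
less than $a+\omega$. For sequences $x,y$ of elements of $\K$, write $x\sim y$
if, for some $m$, they have sequences of codes which are related by $\sim_m$.
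Thus $x\sim y$ implies that $j_t(x_t)=y_t$ for almost all $t$. The point is that
the definition of $\sim$ mentions only the core model and $\langle c_t\rangle$.
So it makes sense in $H$, and it does not depend on the covering set.

\begin{lem}\label{lem:capture}
For all sufficiently large $i<\delta$, $j_{i\delta}(E_i)$ is an extender of
$\K$.
\end{lem}

\begin{proof}
Suppose that $\langle i(t)\rangle$ is a cofinal sequence of counterexamples.
Since $M_\delta$ and $\K$ agree below $c$, we may assume that $j_t(c_t)=c$. Let
$E$ be the $\mo$-least extender of $M_\delta$ on $c$ which is not an extender of
$\K$. We may assume that $E=j_t(F_t)$, where either $F_t=E_t$ for all $t$, or
$F_t\mo E_t$ for all $t$.

Each generator $b$ of $E$ has a code in $\K$ whose preimages are in $\K$. This
is trivial for $b=c$. Otherwise $E\restriction b\mo E$ by the initial segment
condition, and we take a code from the block of $c$ in the ultrapower by
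$E\restriction b$. This works because $E\restriction b$ and its preimages are
extenders of $\K$. So for every finite set $a$ of generators there is
$\langle a_t\rangle\sim\langle a\rangle$.

Whenever $a$ is a finite subset of the length of $E$ and
$\langle a_t\rangle\sim\langle a\rangle$, we have for $Z\in\K$ that
\[
Z\in E_a\iff Z\cap[c_t]^{|a|}\in(F_t)_{a_t}\text{ for almost all }t.
\]
If $F_t=E_t$, the right side says that $a_t\in Z$ for almost all $t$. If
$F_t\mo E_t$, then $\langle F_t\rangle\in H$. In both cases $H$ can define $E$,
contrary to Fact \ref{fact:cov}(2).
\end{proof}

For $i$ as in the lemma and $\tau=j_{i\delta}(c_i)$, the image of $B(c_i)$ is
the block of $\tau$ in an ultrapower of $\K$ by one of its own extenders. So
$j_{i\delta}$ maps $\K|c_i^{(m)}$ into $\K|\tau^{(m)}$, and by $(*)$ it maps all
of $B(c_i)$ into $\K|\tau^{(n)}$. In particular codes go to codes in $\K$. So
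for $m<\omega$ and $x_t\in\K|c_t^{(m)}$,
\begin{equation}\label{eq:sim}
x\sim y\iff j_t(x_t)=y_t\text{ for almost all }t.
\end{equation}

\subsection{Limits of Uncountable Cofinality}

Let (C) hold for $d$, at stage $\delta$, and let $\cf^*(d)>\omega$. For $a<c$ in
$T_d\cup\{d\}$, write $j_{ac}$ for the map between the corresponding stages.
Define the \emph{label} of $c\in T_d$ by $\ell_d(c)=j_{cd}(o(c))$. An
\emph{$\omega$-club} is an unbounded set of ordinals of cofinality $\omega$
which is closed under limits of $\omega$-sequences.

\begin{lem}\label{lem:labels}
\begin{enumerate}
\item If $a_k\nearrow c$ in $T_d$, then $\ell_d(a_k)<\ell_d(c)$ for almost all
$k<\omega$.
\item There are a limit ordinal $\beta_d$ and a tail of $T_d$ such that the
labels of the tail form a cofinal subset of $\beta_d$, while the labels of each
proper initial segment of the tail are bounded in $\beta_d$.
\item For each $a$ in this tail there is an $\omega$-club of $c\in T_d$ such
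that $\ell_d(a)<\ell_d(c)$ and $j_{ac}$ maps $\K|a^{(m)}$ into $\K|c^{(m)}$ for
all $m<\omega$.
\item $M_\delta$ has no increasing cofinal map from $d$ to $\beta_d$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) is Lemma \ref{lem:capture} at the stage of $c$.

(2) Let $\beta_d$ be least such that all labels on some tail are below
$\beta_d$. Suppose that every tail has a proper initial segment whose labels are
cofinal in $\beta_d$. Take $\omega$ successive such segments, and let $c\in T_d$
be their supremum. Choosing $a_k$ in the $k$-th segment with
$\ell_d(a_k)\ge\ell_d(c)$ contradicts (1). This also shows that $\beta_d$ is a
limit.

(3) If $c$ is an $\omega$-limit of points with label at least $\ell_d(a)$, then
$\ell_d(a)<\ell_d(c)$ by (1). So $j_{ac}$ takes the extender used at $a$ to an
extender of $\K$.

(4) Let $\varphi$ be such a map. For large $c\in T_d$ we have
$\varphi\in\ran(j_{cd})$, so $\varphi``c$ is cofinal in
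$\ran(j_{cd})\cap\beta_d$. Choose large $a_k\nearrow c$ in $T_d$ with
$\ell_d(a_{k+1})\ge\varphi(a_k)$. Since $\ell_d(c)\in\ran(j_{cd})\cap\beta_d$,
it is below some $\varphi(a_k)$. This contradicts (1).
\end{proof}

From now on $T_d$ denotes a tail as in (2). The next lemma recovers the
iteration at a point which is singular in $H$. It does so by comparing $X$ with
covering sets that belong to $H$.

\begin{lem}\label{lem:threads}
Let $e<\eta$ be a critical point of the iteration which satisfies (C). Suppose
that in $H$ we have $|e|=\rho<e$, $\cf(e)=\nu$ and $\nu^\omega=\nu<\rho$, and
suppose that $\cf^*(\rho)<\cf^*(e)$. Then $\beta_e\le o(e)$ and
$\cf(\beta_e)=\nu$.
\end{lem}

\begin{proof}
In $H$ there are covering sets $Y$ for $e$ of size $\nu$, containing any given
parameters. By elementarity, everything proved so far applies to them inside
$H$. Since $e$ is inaccessible in $\K$, it satisfies (C) for each $Y$. We write
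$T^Y$, $j^Y_{ac}$, $\ell^Y$ for the resulting objects, transferred to $Y$ by the
inverse of its collapse. The points of cofinality $\omega$ in $T^Y$ form an
$\omega$-club in $e$. Objects without a superscript belong to $X$.

Call a function $x\in H$ a \emph{thread} if its domain is an $\omega$-club
$C\subseteq e$, there is $m<\omega$ with $x(c)\in\K|c^{(m)}$ for all $c\in C$,
and
\[
\langle x(a_k)\mid k<\omega\rangle\sim\langle x(c)\mid k<\omega\rangle
\quad\text{whenever }a_k\nearrow c\text{ in }C.
\]

\emph{Step 1: limits of threads.} Let $x$ be a thread. By \eqref{eq:sim}, for
each $\omega$-limit $c$ of $C\cap T_e$ there is $b(c)<c$ such that
$j_{ac}(x(a))=x(c)$ for all $a\in C\cap T_e$ between $b(c)$ and $c$. The
function $b$ is bounded on a stationary set. So $j_{ae}(x(a))$ is constant on a
tail of $C\cap T_e$. Call this constant $\lim x$, and let $N$ be the set of all
limits of threads.

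The same argument applies to every $Y$ which contains $x$. Conversely, by
\eqref{eq:sim} for $Y$, if $x(c)\in Y\cap\K|c^{(m)}$ and $j^Y_{ac}(x(a))=x(c)$
on an $\omega$-club, then $x$ is a thread there. Any two threads lie in a common
$Y$. It follows that each of $x(c)=x'(c)$ and $x(c)\in x'(c)$ either holds on an
$\omega$-club of $H$ or fails on one, and that applying one thread to another
gives a thread. So $N$ is closed under application of functions, and $(N,\in)$
is isomorphic to the structure of threads modulo $\omega$-clubs, which belongs
to $H$.

\emph{Step 2: producing threads.} Let $z\in H$ be a function on $e$ with
$z(c)\in\K|c^{(m)}$ for all cardinals $c>\rho$ of $\K$. Take $Y$ containing $z$.
By Lemma \ref{lem:labels}(3) for $Y$, for each $a\in T^Y$ the function
$x_a(c)=j^Y_{ac}(z(a))$ is a thread on some $\omega$-club. We claim that
\begin{equation}\label{eq:birth}
\lim x_a=j_{ae}(z(a))\quad\text{for all sufficiently large }a\in T_e\cap T^Y.
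\end{equation}
Let $a_k\nearrow c$ in $T_e\cap T^Y$. Then
$\langle z(a_k)\rangle\sim\langle j^Y_{a_kc}(z(a_k))\rangle$ by \eqref{eq:sim}
for $Y$. So $j_{a_kc}(z(a_k))=j^Y_{a_kc}(z(a_k))$ for almost all $k$, by
\eqref{eq:sim} for $X$. As in Step 1, we get $b<e$ and stationarily many $c$ of
cofinality $\omega$ such that $j_{ac}(z(a))=j^Y_{ac}(z(a))$ for all
$a\in T_e\cap T^Y$ between $b$ and $c$. For a fixed $a>b$, cofinally many of
these $c$ are in the domain of $x_a$. This proves \eqref{eq:birth}.

\emph{Step 3: $j_{ae}(u)\in N$ for all large $a\in T_e$ and all
$u\in\K|a^{(m)}$.} Here ``large'' means above $\rho$. We use induction on $m$.
For $m=0$, use a constant thread.

Let $u\in\K|a^{(m+1)}$. Then $j_{ac}(u)\in\K|c^{(m+1)}$ for an $\omega$-club of
$c\in T_e$. By weak covering, $\cf(c^{(m+1)})=\rho$ for all cardinals $c$ of
$\K$ between $\rho$ and $e$. Choose in $H$ increasing cofinal maps
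$p_c:\rho\to c^{(m+1)}$. Since $\cf^*(\rho)<\cf^*(e)$, there is one $\zeta<\rho$
such that $j_{ac}(u)\in\K|p_c(\zeta)$ for stationarily many $c$ of cofinality
$\omega$. Let $z(c)$ be the least map in $\K$ from $c^{(m)}$ onto
$\K|p_c(\zeta)$. By \eqref{eq:birth}, $j_{ce}(z(c))\in N$ for one of these $c$.
Write $j_{ac}(u)=z(c)(v)$ with $v<c^{(m)}$. Then $j_{ce}(v)\in N$ by induction,
and so $j_{ae}(u)=j_{ce}(z(c))(j_{ce}(v))\in N$.

\emph{Step 4: conclusion.} We now know that $N$ is the union of the sets
$j_{ae}``B(a)$ for large $a\in T_e$. This union is transitive by Lemma
\ref{lem:labels}(3). So $N$ is the transitive collapse of a structure in $H$,
and both $N$ and the operation $\lim$ belong to $H$.

If $o(e)<\beta_e$, then the extender used at $e$ is $j_{ae}(F)$ for some large
$a\in T_e$ with $\ell_e(a)>o(e)$. Then $F\in B(a)$, so that extender is in $N$.
This contradicts Fact \ref{fact:cov}(2). So $\beta_e\le o(e)$.

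Finally apply Step 2 to $z(a)=o(a)$, and let $y(a)=\lim x_a$ for $a\in T^Y$.
Then $y\in H$, and $y$ orders $T^Y$ in the same way as $\ell^Y$. By
\eqref{eq:birth}, $y$ agrees with $\ell_e$ on an $\omega$-club. By Lemma
\ref{lem:labels}(2),(3) for $X$, the values of $y$ on this $\omega$-club form a
cofinal subset of $\beta_e$. By the same clauses for $Y$, the values of $y$ on
any proper initial segment of $T^Y$ are bounded by one of them. So
$\cf(\beta_e)=\cf(e)=\nu$.
\end{proof}

\section{Gap $n$ at a Singular Cardinal}\label{sec:sing}

We prove Theorem \ref{thm:main}. Assume $(*)$, and assume that all large regular
cardinals below $\kappa$ are successors. We shall reach a contradiction. By Fact
\ref{fact:pcf}(1) there is a set of class $n$.

\subsection{Building a Covering Set}

\begin{lem}\label{lem:X}
Let $\mu=(2^\omega)^+$. There is a covering set $X$ for $\kappa$ such that:
\begin{enumerate}
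\item If $F\in H$ has class $1$, then $\cf^*(F(d))=\mu$ for almost all $d$.
\item If $F\in H$ has class $n-1$, then $\cf^*(F(d))=\mu^+$ for almost all $d$.
\item The critical points $c_i$, $i<\Theta$, are cofinal in $\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Work in $V$, and equip $H_\theta$ with a well order. By \cite{S3} there are a
sequence $\langle a_\zeta\mid\zeta<\kappa^+\rangle$ and stationarily many
$\alpha<\kappa^+$ with the following property: $\alpha$ has a cofinal subset $A$
of order type $\mu$ whose proper initial segments are all among the $a_\zeta$,
$\zeta<\alpha$. Let $\vec N=\langle N_b\mid b<\mu^+\rangle$ be an increasing
chain of elementary submodels of $H_\theta$ of size $\kappa^{+(n-2)}$, with
$\kappa^{+(n-2)}\cup\{\langle a_\zeta\rangle\}\subse N_0$ and
$\vec N\restriction(b+1)\in N_{b+1}$. Here and below $\subse$ means inclusion.
Let
\[
P=\mu^+\cup\{\langle a_\zeta\rangle\}\cup
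\{\vec N\restriction(b+1)\mid b<\mu^+\}.
\]
Choose $\alpha$ and $A$ as above such that the Skolem hull of $P\cup\alpha$
meets $\kappa^+$ in $\alpha$. Let $X$ be the Skolem hull of
$P\cup\{A\cap\zeta\mid\zeta<\alpha\}$.

Then $\sup(X\cap\kappa^+)=\alpha$ has cofinality $\mu$, and
$\sup(X\cap\kappa^{+(n-1)})=\sup\bigcup_b(N_b\cap\kappa^{+(n-1)})$ has
cofinality $\mu^+$. A countable subset of $X$ is contained in the hull, taken in
some $N_{b+1}$, of $\mu^+$ and finitely many elements of $X$. That hull belongs
to $X$, and it has only $\mu^+$ countable subsets. So ${}^\omega X\subseteq X$.

Since $H$ is countably closed, a scale of $H$ for $F$ really is cofinal in
$\prod F$. As $\mu>2^\omega$ and $\mu^\omega=\mu$, this gives (1) and (2).

If (3) fails, then by Fact \ref{fact:cov}(3),(4) there are $h\in K$ and
$l<\kappa$ with $X\cap\kappa\subseteq h[l]$. Let $D\in X$ have class $n$. There
are only $\kappa^+$ functions $d\mapsto\sup(g[l']\cap d)$ with $g\in K$ and
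$l'<\kappa$. So some element of $X\cap\prod D$ eventually dominates all of them,
which is absurd.
\end{proof}

Fix such an $X$, with $\eta=\kappa$. By (3), Lemmas
\ref{lem:range}--\ref{lem:capture} apply with $\delta=\Theta$ and $c=\kappa$.

\subsection{Main Lemma}

Let $D\in H$ have class $n$.

\begin{lem}\label{lem:one}
Let $F(d)\le d$ be regular in $\K$, with $\cf(F(d))$ tending to $\kappa$.
Suppose that $h_\Theta[l_d]\cap F(d)$ is cofinal in $F(d)$, where $l_d<F(d)$.
Then $F$ has class $1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:range}(1), the $\kappa^+$ many functions
$d\mapsto\sup(g[l_d]\cap F(d))$, $g\in\K$, are cofinal in $\prod F$.
\end{proof}

So almost every $d\in D$ satisfies (B) or (C). We treat the two cases together,
with the following notation.

\smallskip\noindent
\emph{Case (B): $d=c_i^{(m)}$.} Put $c_d=c_i$ and $j_d=j_{i\Theta}$. Put
$T_d=\beta_d=d$, and let $\ell_d$ be the identity.

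\smallskip\noindent
\emph{Case (C), at stage $\delta$.} Put $c_d=d$ and $j_d=j_{\delta\Theta}$. Let
$T_d$, $\beta_d$, $\ell_d$ be as in Lemma \ref{lem:labels}.

\smallskip
In both cases put
\[
\tau_d=j_d(c_d),\qquad \beta^*_d=j_d(\beta_d),\qquad \ell^*_d=j_d\circ\ell_d.
\]
For almost all $d$ we have $\tau_d\le\kappa$, and the values of $\ell^*_d$ are
cofinal in $\ran(j_d)\cap\beta^*_d$. By Lemma \ref{lem:capture} we have
$\beta^*_d<\tau_d^{(n)}$ in case (B). In case (C) all values of $\ell^*_d$ are
below $o(\tau_d)$, which is in $\ran(j_d)$. So there
$\beta^*_d\le o(\tau_d)\le\tau_d^{(n)}$.

\begin{lem}\label{lem:def}
The following relation between functions $y,w$ on an unbounded subset of $D$
belongs to $H$: for almost all $d$, $y(d)\in T_d$ and $\ell^*_d(y(d))=w(d)$.
\end{lem}

\begin{proof}
In case (B) this is \eqref{eq:sim}. In case (C) we have
$\ell^*_d(c_i)=j_{i\Theta}(o(c_i))$, so by \eqref{eq:sim} it is enough to
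recognize when $y(d)\in T_d$ for almost all $d$. For $\min T_d\le y(d)<d$, we
claim that this holds iff for every $g\in\K$ from $[\kappa]^{<\omega}$ to
$\kappa$, the set $g[y(d)]$ is disjoint from $[y(d),d)$ for almost all $d$.

If $c_i\in T_d$, then $\ran(j_{i\Theta})$ is disjoint from $[c_i,d)$. This gives
one direction. For the other, by Lemma \ref{lem:range}(1) it is enough to see
that $h_\Theta[y]$ meets $[y,d)$ whenever $\min T_d<y<d$ and $y\notin T_d$. If
$y=c_i$, then $j_{i\Theta}(c_i)$ is in both sets. If $c_i<y\le c_i^{(n)}$, then
$c_i^{(n)}$ is in both sets. Otherwise $y\in h_\Theta[y]$.
\end{proof}

In case (C) write $d=\rho_d^+$. For $c\in T_d$ above $\rho_d$, weak covering
gives $\cf(c^{(m)})=\rho_d$ for all $m\ge1$. Moreover
$c^{(1)}\subseteq h_\Theta[c+1]$. So by Lemma \ref{lem:one}, if (C) holds
unboundedly often, then
\begin{equation}\label{eq:rho}
d\mapsto\rho_d\text{ has class }1.
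\end{equation}

\begin{lem}\label{lem:small}
For almost all $d\in D$, $\beta^*_d<\kappa^{+n}$.
\end{lem}

\begin{proof}
Otherwise (C) holds and $\beta^*_d=\kappa^{+n}$ on an unbounded set. Since
$n\ge3$, we can choose there $y(d)\in T_d$ above $\rho_d$ with
$\ell^*_d(y(d))>\kappa^{++}$. Let $j$ be the map from the stage of $y(d)$ to
$M_\Theta$. Then $j(y(d))=\kappa<\kappa^{++}<j(y(d)^{(n)})$, and $\kappa^{++}$
is a cardinal of the image of the block of $y(d)$. So $\kappa^{++}=j(F(d))$,
where $F(d)=y(d)^{(m)}$ for some $m$ with $1\le m<n$.

Each $\xi<\kappa^{++}$ has a preimage below $F(d)$ for almost all $d$. By
\eqref{eq:sim}, $H$ can choose such sequences of preimages for all $\xi$. They
form a scale for $F$, because $\cf^*(\kappa^{++})>\omega$. So $F$ has class $2$.
But $\cf(F(d))=\rho_d$, contrary to \eqref{eq:rho}.
\end{proof}

\begin{lem}[Main Lemma]\label{lem:main}
For almost all $d\in D$ there are $b_d<d$, regular in $\K$, and a continuous
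increasing cofinal map $\varphi_d:b_d\to\beta_d$ such that $b_d\le c_d$ and
$j_d(\varphi_d)\in\K$. The function $d\mapsto b_d$ has class $n$.
\end{lem}

\begin{proof}
Suppose that $\cf^{\K}(\beta^*_d)>\tau_d$ on an unbounded set $D'$. Let
$\beta=\sup_{d\in D'}\beta^*_d$. By Lemma \ref{lem:small} we may assume that
$\beta<\kappa^{+n}$. As also $\beta\le\kappa^{(n)}$, there are fewer than
$\kappa^{+n}$ functions $g:[\kappa]^{<\omega}\to\beta$ in $\K$. For each such
$g$ let $w_g(d)=\sup(g[\tau_d]\cap\beta^*_d)$. For almost all $d$ this is in
$\ran(j_d)\cap\beta^*_d$. So, by Lemma \ref{lem:def}, $H$ can choose functions
$y_g$ such that $y_g(d)\in T_d$ and $\ell^*_d(y_g(d))>w_g(d)$ for almost all
$d\in D'$.

Given $y\in\prod D'$, choose $y'(d)\in T_d$ whose label bounds the labels of
$T_d\cap(y(d)+1)$. By Lemma \ref{lem:range}(2) there is $g$ with
$\ell^*_d(y'(d))\le w_g(d)$ for almost all $d$. Then $y_g(d)>y(d)$ for almost
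all $d$. So the $y_g$ are cofinal in $\prod D'$, which is impossible since $D'$
has class $n$.

Hence $\cf^{\K}(\beta^*_d)\le\tau_d$ for almost all $d$. The least continuous
increasing map in $\K$ from this cofinality cofinally into $\beta^*_d$ is
definable from $\beta^*_d$ and $\K|\kappa^{(n+1)}$. So for almost all $d$ it has
the form $j_d(\varphi_d)$. The domain $b_d$ of $\varphi_d$ is regular in $\K$
and at most $c_d$. In case (C), $b_d\ne d$ by Lemma \ref{lem:labels}(4). So
$b_d<d$.

In case (C), shrink $T_d$ so that $b_d<c$ and $\varphi_d\in\ran(j_{cd})$ for all
$c\in T_d$. In both cases let $\sigma_d(y)$, for $y<d$, be the least $\sigma$
such that $\varphi_d(\sigma)$ bounds the labels of $T_d\cap y$. Then
$\sigma_d:d\to b_d$ is weakly increasing and cofinal. By Lemma \ref{lem:def},
$H$ can compute the induced map from $\prod D$ to $\prod b_d$, up to bounded
error. So $d\mapsto b_d$ has class $n$.
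\end{proof}

\subsection{The Descent}

Put $s(d)=\cf(b_d)<d$. The value of $s(d)$ does not depend on $D$, and $s$ has
class $n$ on every set of class $n$. Start with a set of class $n$, close it
under $s$ wherever $s$ is defined, and apply Fact \ref{fact:pcf}(2). We obtain a
set $D$ of class $n$ such that $s(d)\in D$ for almost all $d\in D$.

We now lower the class one step at a time. Let $D_0=D$. Given $D_r$ of class
$n-r\ge2$, fix a scale for it, and fix $\xi_r$ of cofinality
$\kappa^{+(n-r-1)}$. Let $e_r$ be an exact upper bound of the first $\xi_r$
functions, and let $\Delta_r(x)=\cf(e_r(x))\le x$. On the bounded set where
$e_r(x)$ is not a limit ordinal below $x$, let $\Delta_r(x)=\omega$. Put
$D_{r+1}=\Delta_r``D_r$ and $\partial_r=\Delta_{r-1}\circ\dots\circ\Delta_0$,
where $\partial_0$ is the identity. By Fact \ref{fact:pcf}(3), $\partial_r$ has
class $n-r$.

The choice of the $\xi_r$ is governed by the following observation. Suppose that
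$F$ and $G$ have class $m\ge2$, with given scales. Suppose that
$\sigma_d:F(d)\to G(d)$ are weakly increasing and cofinal, and that $H$ can
compute the induced map on the products. The image of the first scale and the
second scale interleave below each point of a club of $H$. So if $\xi$ is in
this club and has cofinality $\kappa^{+(m-1)}$, and $e,e'$ are the exact upper
bounds of the two scales at $\xi$, then
\begin{equation}\label{eq:match}
\sigma_d``e(d)\text{ is a cofinal subset of }e'(d)\text{ for almost all }d.
\end{equation}

\begin{lem}\label{lem:descent}
The $\xi_r$ can be chosen so that $\partial_{n-1}(d)=\partial_{n-1}(s(d))$ for
almost all $d\in D$.
\end{lem}

\begin{proof}
If $\partial_r(d)=\partial_r(s(d))$, then the same holds for all later $r$. We
treat the two cases of Lemma \ref{lem:tri} separately. Each asks that the
$\xi_r$ lie in certain clubs, so they can be satisfied together. Scales are
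transferred from the cofinalities of ordinals to the ordinals themselves by
continuous increasing cofinal maps in $H$.

\emph{Case (B).} Write $c=c_d$. We show by induction on $r$ that for almost all
$d$, either $\partial_r(d)=\partial_r(s(d))$, or there are $a,b$ such that:
\begin{enumerate}
\item $a=c^{(m)}$ with $2\le m\le n-r$, and $b\le c$ is regular in $\K$.
\item $\cf^{\K}(j_d(a))=j_d(b)$.
\item $\cf(a)=\partial_r(d)$ and $\cf(b)=\partial_r(s(d))$.
\end{enumerate}
For $r=n-1$ clause (1) is impossible, so this suffices. For $r=0$ take $a=d$ and
$b=b_d$. Here $m\ge2$, because $j_d(c^{(1)})=\tau_d^{(1)}$ is regular in $\K$.

Given $a$ and $b$ for $r$, let $j_d(\varphi)$ be the least continuous increasing
cofinal map in $\K$ from $j_d(b)$ to $j_d(a)$. Send $y<a$ to the least $\sigma$
with $\varphi(\sigma)\ge y$. By \eqref{eq:sim}, $H$ can compute the induced map
on products. Let $e<a$ and $e'<b$ be the values at $d$ of the exact upper bounds
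at $\xi_r$. Then $\cf(e)=\partial_{r+1}(d)$ and $\cf(e')=\partial_{r+1}(s(d))$.
By \eqref{eq:match}, $e=\varphi(e')$.

Let $a'=\cf^{\K}(e)$ and $b'=\cf^{\K}(e')$. Since $j_d$ fixes $e'$ and $b'$, and
maps $B(c)$ into $\K$,
\[
\cf^{\K}(j_d(a'))=\cf^{\K}(j_d(e))=\cf^{\K}(j_d(\varphi)(e'))=b'.
\]
If $a'\le c^{(1)}$, then $j_d(a')$ is regular in $\K$. So $a'=b'$, and
$\partial_{r+1}(d)=\partial_{r+1}(s(d))$. Otherwise $a'=c^{(m')}$ with
$2\le m'<m$, and $a',b'$ satisfy (1)--(3) for $r+1$.

\emph{Case (C).} Here one step is enough. Let $e<d$ and $e'<b_d$ be the values
at $d$ of the exact upper bounds at $\xi_0$. For almost all $d$ we have
$\rho_d<e$, $\cf(e)=\partial_1(d)$ and $\cf(e')=\partial_1(s(d))$. Apply
\eqref{eq:match} to the maps $\sigma_d$ of the Main Lemma. It shows that the
labels of $T_d\cap e$ are cofinal in $\varphi_d(e')$, and that the labels of
each proper initial segment are bounded there. So $e$ is a limit point of $T_d$,
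and hence $e\in T_d$. Also $e$ satisfies (C), and $T_e$ agrees with $T_d\cap e$
on a tail. Writing $\varphi_d=j_{ed}(\varphi)$, we get $\beta_e=\varphi(e')$.
Thus in the model at the stage of $e$, the cofinality of $\beta_e$ is
$\cf^{\K}(e')$.

Let $\nu=\partial_1(d)\le\rho_d$. The function $\partial_1$ has class $n-1\ge2$,
while $d\mapsto\rho_d$ has class $1$. So for almost all $d$ we have
$\nu^\omega=\nu<\rho_d$, and by Lemma \ref{lem:X},
$\cf^*(\rho_d)=\mu<\mu^+=\cf^*(e)$. Lemma \ref{lem:threads} now gives
$\beta_e\le o(e)\le e^{(n)}$ and $\cf(\beta_e)=\nu$.

The cofinality of $\beta_e$ in $\K$ is not any of $e^{(1)},\dots,e^{(n)}$, since
these have cofinality $\rho_d\ne\nu$. So it is at most $e$. The model at the
stage of $e$ contains $B(e)$ and has the same subsets of $e$ as $\K$, so it
computes the same cofinality. Therefore $\cf^{\K}(\beta_e)=\cf^{\K}(e')$, and
\[
\partial_1(d)=\cf(\beta_e)=\cf(e')=\partial_1(s(d)).\qedhere
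\]
\end{proof}

We can now finish the proof of Theorem \ref{thm:main}. Fix $d_0<\kappa$ such
that for all $d\in D$ above $d_0$ we have $s(d)\in D$, $s(d)<d$ and
$\partial_{n-1}(d)=\partial_{n-1}(s(d))$. Starting from any $d\in D$ above
$d_0$, finitely many applications of $s$ lead to some $d'\le d_0$ in $D$. Then
\[
\partial_{n-1}(d)=\partial_{n-1}(d')\le d_0 .
\]
But $\partial_{n-1}$ has class $1$, so it tends to $\kappa$. This contradiction
proves the theorem.\qed

\begin{rem}
For $n=2$ the argument breaks down in Lemma \ref{lem:small}, as it must by
\cite{G1}. The labels can then be cofinal in $\kappa^{++}$ without any of them
exceeding $\kappa^{++}$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AM} U. Abraham and M. Magidor, Cardinal arithmetic, in \emph{Handbook
of Set Theory}, Springer, 2010.
\bibitem{BS} Y. Ben Shalom, On the Woodin construction of failure of GCH at a
measurable cardinal, arXiv preprint, 2017.
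\bibitem{C} J. Cummings, Iterated forcing and elementary embeddings, in
\emph{Handbook of Set Theory}, Springer, 2010.
\bibitem{FH1} S.-D. Friedman and R. Honzik, Easton's theorem and large
cardinals, \emph{Ann. Pure Appl. Logic} 154 (2008).
\bibitem{FH2} S.-D. Friedman and R. Honzik, Easton's theorem and large cardinals
from the optimal hypothesis, \emph{Ann. Pure Appl. Logic} 163 (2012).
\bibitem{G1} M. Gitik, The negation of the singular cardinal hypothesis from
$o(\kappa)=\kappa^{++}$, \emph{Ann. Pure Appl. Logic} 43 (1989), 209--234.
\bibitem{G2} M. Gitik, The strength of the failure of the singular cardinal
hypothesis, \emph{Ann. Pure Appl. Logic} 51 (1991), 215--240.
\bibitem{G3} M. Gitik, On measurable cardinals violating the continuum
hypothesis, \emph{Ann. Pure Appl. Logic} 63 (1993).
\bibitem{GK} M. Gitik and O. Keshet, Building generics over ultrapowers by
extenders, arXiv:2612.42773.
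\bibitem{GMa1} M. Gitik and M. Magidor, The singular cardinal hypothesis
revisited, in \emph{Set Theory of the Continuum}, Springer, 1992, 243--279.
\bibitem{GMa2} M. Gitik and M. Magidor, Extender based forcings, \emph{J.
Symbolic Logic} 59 (1994).
\bibitem{GM} M. Gitik and W. Mitchell, Indiscernible sequences for extenders,
and the singular cardinal hypothesis, \emph{Ann. Pure Appl. Logic} 82 (1996),
273--316; arXiv:math/9507214.
\bibitem{LS} K. Liu and S. Shelah, Cofinalities of elementary substructures of
structures on $\aleph_\omega$, \emph{Israel J. Math.} 99 (1997).
\bibitem{Mi} W. Mitchell, On the singular cardinal hypothesis, \emph{Trans.
Amer. Math. Soc.} 329 (1992); arXiv:math/9204202.
\bibitem{MS} W. Mitchell and E. Schimmerling, Weak covering without countable
closure, \emph{Math. Res. Lett.} 2 (1995).
\bibitem{S1} S. Shelah, \emph{Proper Forcing}, Lecture Notes in Math. 940,
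Springer, 1982.
\bibitem{S2} S. Shelah, \emph{Cardinal Arithmetic}, Oxford Logic Guides 29,
1994.
\bibitem{S3} S. Shelah, Advances in cardinal arithmetic, in \emph{Finite and
Infinite Combinatorics in Sets and Logic}, Kluwer, 1993.
\end{thebibliography}

\end{document}
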